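\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Con}[The]{Conjecture}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[The]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\tA}{\widetilde{\mathcal A}}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\tG}{\widetilde{\mathcal G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gap}{\operatorname{gap}}

\title[Ma\~n\'e's conjecture and asymptotic trajectories]{Ma\~n\'e's conjecture and asymptotic trajectories for $C^2$ generic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 37Jxx; Secondary 37Dxx}
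\keywords{Ma\~n\'e's Conjecture, Aubry Mather Theory, Arnold Diffusion, Variational Method, Asymptotic Trajectory}

\begin{document}
\begin{abstract}
In this paper we study the systems
\[
L(q,\dot q,t)+V(q,t),\quad (q,\dot q)\in TM,
\]
where $L$ is a Tonelli Lagrangian on a closed manifold of any dimension, autonomous or periodic in time, and $V$ is a $C^2$ generic potential. No closeness to an integrable system is assumed. We prove Ma\~n\'e's conjecture in the $C^2$ topology: for an open and dense set of potentials, the Aubry set is a single hyperbolic periodic orbit or fixed point.

With these orbits as a skeleton we obtain global Arnold diffusion in the time-periodic case. For a generic potential, the minimizing sets of any two cohomology classes are joined by an asymptotic trajectory. If $H^1(M,\R)\neq0$, there are also trajectories whose velocity tends to infinity.
\end{abstract}
\maketitle

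\section{Introduction}
\subsection{Statement of Main Results}

In a nearly integrable system
\[
H(p,q,t)=h(p)+\epsilon f(p,q,t),\quad (q,p)\in T^*\T^n,\quad t\in\T=\R/\Z,
\]
most of the phase space is filled with KAM tori. The quasi-ergodic hypothesis predicts that for $n\geq2$ a single trajectory typically visits the neighborhoods of all of them. Arnold \cite{Ar} found the first mechanism for such motions. Zhang and Cheng \cite{ZC} constructed perturbations with a trajectory asymptotic to a given torus, and Guardia and Kaloshin \cite{GK} found trajectories accumulating on a large set of tori. See \cite{CY,Ch,BKZ,KZ} for generic diffusion along resonances.

The variational proofs of these results have two steps: one locates the Aubry sets inside hyperbolic objects, and then one connects them. Normal forms are used for the first step. But Aubry sets exist for every convex system, near integrable or not, and each step has a conjectural form in that generality.

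\begin{Con}[Ma\~n\'e \cite{Ma1,Ma2}]\label{ConA}
Let $L$ be a Tonelli Lagrangian. For a generic potential $V$, the Lagrangian $L+V$ has a unique minimizing measure, supported on a periodic orbit or a fixed point.
\end{Con}

The second conjecture goes back to Mather's work on connecting orbits \cite{Mat2}.

\begin{Con}\label{ConB}
A generic time-periodic Tonelli Lagrangian on $\T^n$, $n\geq2$, has trajectories which connect the minimizing sets of different cohomology classes, and trajectories with unbounded velocity.
\end{Con}

Ma\~n\'e \cite{Ma1} proved the uniqueness part of Conjecture \ref{ConA}. Periodicity has been studied mainly in the $C^2$ topology, which corresponds to $C^1$ perturbations of the flow. Figalli and Rifford \cite{FR} closed Aubry sets by $C^2$-small potentials, assuming that there is a sufficiently smooth critical solution or subsolution. Contreras, Figalli and Rifford \cite{CFR} proved that on surfaces the Aubry set is $C^2$ generically hyperbolic, and Contreras \cite{Co2} used this to prove the $C^2$ conjecture for autonomous systems on surfaces. To our knowledge it has remained open in higher dimensions.

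The $C^1$ connecting lemmas \cite{BC,ABC} do not settle either conjecture, for two reasons.
\begin{enumerate}
\item A potential cannot be localized in phase space. It acts on every strand of a trajectory whose projection meets its support.
\item An orbit produced by a closing lemma need not be minimizing.
\end{enumerate}

Let $M$ be a closed connected Riemannian manifold. Let $L$ be a $C^\infty$ Tonelli Lagrangian: it is superlinear in the velocity $v$, and $\partial_{vv}L$ is positive definite. We consider two cases.
\begin{itemize}
\item {\bf Autonomous case:} $L=L(q,v)$. We put $N=M$.
\item {\bf Periodic case:} $L=L(q,v,t)$ with $t\in\T$. We put $N=M\times\T$ and assume that the Hamiltonian satisfies
\begin{equation}\label{complete}
|\partial_tH|+|\partial_pH|\leq C(1+|H|).
\end{equation}
\end{itemize}
Condition (\ref{complete}) keeps the flow complete when a bounded force is added. It holds for all mechanical and magnetic systems. A {\bf potential} is a function on $N$. The Mather, Aubry and Ma\~n\'e sets and the set of minimal orbits,
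\[
\tM(c)\subset\tA(c)\subset\tN(c)\subset\tG(c),\quad c\in H^1(M,\R),
\]
are recalled in Subsection \ref{review}.

\begin{The}[Main Result I]\label{main1}
In both cases, and for any dimension of $M$, fix $c\in H^1(M,\R)$. Let $O_c$ be the set of $V\in C^2(N)$ such that the Ma\~n\'e set $\tN(c)$ of $L+V$ is a single hyperbolic periodic orbit or hyperbolic fixed point. Then $O_c$ is open and dense in $C^2(N)$.

Moreover, for every $V$ in a residual subset of $C^2(N)$, the set $\{c: V\in O_c\}$ is open and dense in $H^1(M,\R)$.
\end{The}

For an autonomous periodic orbit, hyperbolicity is meant within its energy level.

\begin{The}[Main Result II]\label{main2}
In the periodic case, suppose $H^1(M,\R)\neq0$. For every $V$ in a residual subset of $C^2(M\times\T)$, the system $L+V$ has the following properties.
\begin{enumerate}
\item Given classes $(c_i)_{i\in\Z}$ and neighborhoods $U_i$ of $\tN(c_i)$, some trajectory visits the $U_i$ in the given order.
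\item For any two classes $c^-,c^+$, some trajectory has its $\alpha$-limit set in $\tG(c^-)$ and its $\omega$-limit set in $\tG(c^+)$.
\item For any class $c^-$, some trajectory has its $\alpha$-limit set in $\tG(c^-)$ and satisfies $|\dot q(t)|\to\infty$ as $t\to+\infty$.
\end{enumerate}
\end{The}

\begin{Rem}
These theorems prove Conjectures \ref{ConA} and \ref{ConB} in the $C^2$ topology only. Our perturbations are smooth, but they are not small in $C^r$ for $r>2$. Thus we do not reach the regularity of KAM theory, where the results of \cite{ZC,GK} lie, and we do not prove the quasi-ergodic hypothesis.
\end{Rem}

\subsection{Outline of the Proof}

Normalize $L$ so that the minimal mean action is zero. A closed curve has a period $T$ and an action $A\geq0$.

$\bullet$ First, we create closed curves of very small action. Add a potential which vanishes on a given closed curve and grows quadratically away from it. The new minimizing measure concentrates within distance $O(\sqrt{A/T})$ of the curve. By the pigeonhole principle it has a close return in time $O(T)$, which gives a closed curve of action $O(A/T)$. One power of $T$ is gained however small the potential is. After $a$ steps, each of size $\epsilon/a$, the product $AT^a$ is as small as we like. This step uses neither hyperbolicity nor regularity of subsolutions.

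$\bullet$ Second, we minimize $AT^a$. Two close strands would allow us to cut the period in half, so the strands of the minimizer are at least $c\sqrt{2^aA}$ apart.

$\bullet$ Third, we dig a quadratic channel along this curve. Minimizing orbits cannot leave the channel. Closing one lap costs a bounded multiple of the squared distance to the curve, while the channel charges $\epsilon T$ times that square. For large $T$ the curve itself must be minimizing.

$\bullet$ Finally, we connect the resulting hyperbolic orbits. A weak force which is closed but not exact makes minimizers drift from one class to the next. We restore exactness in the gaps between the strands of one such minimizer. The corrections for successive classes oscillate on very different scales, which lets us keep their sum small in $C^2$.

Several ingredients are borrowed. Perturbing by a distance function to a well separated periodic orbit comes from ergodic optimization \cite{YH,Co1}, and the halving of periods appears in \cite{HLMXZ}. In those works good periodic approximations come from hyperbolicity, as in \cite{BQ}. Our first step replaces that input; concentrating optimal measures near a periodic orbit was used by Morris \cite{Mo} to lower their entropy. Lemma \ref{exchange} is a form of Mather's crossing lemma \cite{Mat1}, Lemma \ref{hyp} is essentially due to Contreras and Iturriaga \cite{CI}, and Lemma \ref{step} uses the width function of Alberti, Cs\"ornyei and Preiss \cite{ACP}.

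The paper is organized as follows. Section \ref{S2} contains the first two steps and Section \ref{S3} the third. Section \ref{S4} builds transition chains. The main theorems are proved in Section \ref{S5}, and two elementary lemmas are proved in the Appendix.

\subsection{Brief review of Mather Theory and weak KAM solutions}\label{review}

The facts in this subsection are standard; see \cite{Mat1,Mat2,Ma1,Be,CIb,Fa}. In the periodic case a curve $\gamma(t)$ is regarded as the curve $(\gamma(t),t)$ in $N$, and distances are measured in $N$.

A {\bf loop} is an absolutely continuous closed curve in $N$ of period $T\geq1/2$. In the periodic case $T$ is an integer. We write $A_L(\gamma)$ for the action, taken over one period if $\gamma$ is a loop, and set
\[
m(L)=\inf_{\gamma}A_L(\gamma)/T .
\]
A loop which attains this infimum is called {\bf minimizing}.

A curve $\xi:\R\to M$ is {\bf minimal} if each of its arcs minimizes the action among curves with the same endpoints and the same time interval. It is {\bf semi-static} if each arc minimizes the action of $L-m(L)$ among curves of any duration with the same endpoints in $N$. The corresponding orbits form the sets $\tG$ and $\tN$. The projected Aubry set consists of the points of $N$ lying on loops of arbitrarily small $(L-m(L))$-action, and $\tA$ is the part of $\tN$ above it. The Mather set $\tM$ is the closure of the union of the supports of minimizing measures. The sets for a class $c$ are obtained by replacing $L$ with $L-\omega_c$, where $\omega_c$ is a closed form of class $c$. They are all nonempty, compact and invariant.

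\begin{itemize}
\item[\bf F1.] Minimizers with fixed endpoints, and minimizers among loops of fixed period, exist and solve the Euler--Lagrange equation. For durations at least $1/2$ their speed is bounded, uniformly for bounded $c$ and $C^2$-bounded potentials.
\item[\bf F2.] $m(L)$ is the minimum of $\int L\,d\mu$ over invariant probability measures, and it is attained by an ergodic one. If $\mu$ is compactly supported and invariant for $L+W$, where $W$ is a potential, then still $\int L\,d\mu\geq m(L)$. A minimizing loop is a periodic orbit or fixed point in $\tM$.
\item[\bf F3.] $\tA$ is a Lipschitz graph over its projection to $N$. Its periodic orbits and fixed points are minimizing loops. If the minimizing measure is unique, then $\tN=\tA$. Uniqueness holds for a $C^\infty$ dense set of potentials. In the autonomous case $\tN$ lies in the energy level $-m(L)$.
\item[\bf F4.] $\tN(c)$ and $\tG(c)$ are upper semicontinuous in $(c,V)$, when the potentials stay $C^2$-bounded and converge uniformly.
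\item[\bf F5.] There are continuous functions $u^\pm$ on $N$, the weak KAM solutions, whose increment along any arc is at most its $(L-m(L))$-action. An arc is {\bf calibrated} if equality holds. Each point is the end of a backward half-orbit calibrated by $u^-$, and the start of a forward half-orbit calibrated by $u^+$. A curve calibrated on all of $\R$ is semi-static.
\end{itemize}

\section{Exchange of strands and choice of a closed curve}\label{S2}

In Sections \ref{S2} and \ref{S3} we fix a smooth Lagrangian $L_0$ such that
\begin{equation}\label{standing}
\begin{gathered}
m(L_0)=0,\quad\text{the minimizing measure is unique,}\\
\text{and there is no minimizing loop.}
\end{gathered}
\end{equation}
We call $L=L_0+V$ {\bf admissible} if $V$ is smooth, $\|V\|_{C^2}\leq1$ and $\|V\|_{C^0}\leq\delta_0$, where $\delta_0$ is fixed in Lemma \ref{embed}. In these two sections $C,c$ denote positive constants depending only on $L_0$. All solutions under consideration satisfy the speed bound of {\bf F1}, so their accelerations are bounded too.

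\subsection{Exchange of strands}

\begin{Lem}\label{exchange}
There is $g_0>0$ with the following property. Let $\xi_1,\xi_2$ be solutions of an admissible $L$ on $[s-\frac18,s+\frac18]$. Let $g\leq g_0$ be the distance between their positions at time $s$, and $\Delta$ the distance in phase space at that time. Then there are curves $\zeta_1,\zeta_2$ on the same interval, with $\zeta_1$ going from the start of $\xi_1$ to the end of $\xi_2$, and $\zeta_2$ from the start of $\xi_2$ to the end of $\xi_1$, such that
\[
A_L(\zeta_1)+A_L(\zeta_2)\leq A_L(\xi_1)+A_L(\xi_2)+Cg^2-c\Delta^2 .
\]
\end{Lem}

The proof is in the Appendix. We call this operation an {\bf exchange}. By translating time it applies to any two solutions passing through close points of $N$. In the periodic case two points at distance $g$ may have different phases. We then move one of them along its solution for a time at most $g$ to equalize the phases, which only changes $g$ to $Cg$. This adjustment will be understood.

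\begin{Cor}\label{return}
Let $\xi$ be semi-static for an admissible $L$. Suppose $t-s\geq\frac12$ and $g=\dist(\xi(s),\xi(t))$ is small. Then there is a loop $\zeta$ of period $t-s$ which contains $\xi|_{[s+1/8,\,t-1/8]}$ and satisfies
\[
A_{L-m(L)}(\zeta)\leq Cg^2.
\]
\end{Cor}
\begin{proof}
An exchange at the times $s,t$ splits $\xi|_{[s-1,t+1]}$ into the loop $\zeta$ and an arc with the original endpoints. Since $\xi$ is semi-static, the action of this arc is at least that of $\xi|_{[s-1,t+1]}$.
\end{proof}

\begin{Lem}\label{embed}
There are $\delta_0,T_0>0$ such that the following holds for admissible $L$. Let $\xi$ be semi-static, or a closed solution of period at least $T_0$ with $A_{L-m(L)}(\xi)\leq\delta_0$. Then
\begin{equation}\label{bilip}
\dist(\xi(s),\xi(t))\geq c|s-t|\quad\text{for }|s-t|\leq\tfrac12 .
\end{equation}
\end{Lem}
\begin{proof}
In the periodic case this is immediate from the time coordinate.

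In the autonomous case, $\tN=\tA$ for $L_0$, and this set is a Lipschitz graph. A self-intersection or a zero of the velocity on one of its orbits would give a periodic orbit or fixed point, against (\ref{standing}). By compactness, (\ref{bilip}) holds for all solutions that are $C^1$-close to these orbits on a unit interval.

An arc of a loop of normalized action $A$ minimizes the normalized action, with free duration, up to an error $A$. Indeed, replacing the arc by a competitor gives another loop. Hence, as $\delta_0\to0$ and $T_0\to\infty$, every limit of the curves in the statement is semi-static for $L_0$. The lemma follows.
\end{proof}

\subsection{Gaining a power of the period}

\begin{Lem}\label{gain}
Let $L$ be admissible with $m(L)=0$, and suppose it has a loop of period $T$ and action at most $A$, where $A>0$. Let $\lambda>0$ be such that $\eta=\sqrt{2A/(\lambda T)}$ is small. There is a smooth potential $W$ with
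\[
\|W\|_{C^2}\leq C,\qquad 0\leq\lambda W\leq 2A/T,
\]
such that $L^+=L+\lambda W-m(L+\lambda W)$, if admissible, has a loop whose period and action satisfy
\[
T^+\leq CT,\qquad A^+\leq \frac{CA}{\lambda T}.
\]
\end{Lem}
\begin{proof}
Let $\gamma$ minimize the action among loops of period $T$. Its length is at most $CT$. Let $U$ be its $\eta$-neighborhood in $N$. Mollifying a characteristic function at scale $\eta$ gives $W:N\to[0,\eta^2]$ with $W=0$ on $\gamma$, $W=\eta^2$ off $U$ and $\|W\|_{C^2}\leq C$.

Let $\mu$ be an ergodic minimizing measure of $L+\lambda W$; we use the same letter for its projection to $N$. By {\bf F2},
\[
\lambda\eta^2\mu(N\setminus U)\leq\int(L+\lambda W)\,d\mu\leq A/T .
\]
So $\mu(U)\geq\frac12$. The set $U$ is covered by $CT/\eta$ balls of radius $2\eta$, and one of these balls, $E$, has
\[
\mu(E)\geq c\eta/T .
\]

Take a $\mu$-typical orbit $\xi$ and $R\geq1$. Suppose no two of its visits to $E$ are separated by a time in $[\frac12,R]$. Then in each interval of length $R$ all visits lie in a subinterval of length $\frac12$. By (\ref{bilip}) their total duration is at most $C\eta$. The ergodic theorem gives $\mu(E)\leq C\eta/R$, so $R\leq CT$.

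Therefore there are two visits separated by a time in $[\frac12,CT]$, with a larger $C$. Corollary \ref{return} gives a loop of $L^+$-action at most $C\eta^2$.
\end{proof}

\subsection{A closed curve with separated strands}

\begin{defn}
For a loop $\gamma$ of period $T$, let $\gap(\gamma)$ be the minimum of $\dist(\gamma(s),\gamma(t))$ over all $s,t$ with $\dist(s-t,T\Z)\geq\frac14$.
\end{defn}

\begin{Pro}\label{separated}
Let $\epsilon,\kappa>0$ be small and let $\Lambda,T_*$ be large. There is an admissible $L=L_0+V$ with
\[
\|V\|_{C^2}\leq C\epsilon,\quad \|V\|_{C^0}\leq\kappa,\quad m(L)=0,
\]
which has either a minimizing loop, or a loop $\gamma_0$ of period $T$ and action $A>0$ such that
\[
T\geq T_*,\qquad T^2A\leq\kappa,\qquad \gap(\gamma_0)^2\geq\Lambda A,
\]
and $\gamma_0$ has the least action among loops of period $T$.
\end{Pro}
\begin{proof}
Fix an integer $a\geq2$ with $2^a-1\geq C\Lambda$, where $C$ is a large constant, and put $\lambda=\epsilon/a$. By recurrence in the Mather set and Corollary \ref{return}, $L_0$ has a loop of arbitrarily small action $A_0$.

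Starting from this loop, apply Lemma \ref{gain} $a$ times, and stop if a minimizing loop appears. We get Lagrangians $L_j$ with $m(L_j)=0$, and loops whose actions $A_j$ and periods $P_j$ satisfy
\[
A_{j+1}P_{j+1}^{\,j+1}\leq \frac{CA_j}{\lambda P_j}(CP_j)^{j+1}=\frac{C^{j+2}}{\lambda}A_jP_j^{\,j}.
\]
Thus $A_jP_j^{\,j}\leq C_1A_0$ for $j\leq a$, where $C_1$ depends on $\epsilon$ and $a$ but not on $A_0$. Since $P_j\geq\frac12$, all the $A_j$ and the $C^0$ norms of all the perturbations tend to zero with $A_0$. So every step is legitimate for small $A_0$, and $L=L_a$ satisfies the bounds on $V$.

Let $\gamma_0$ minimize $A_L(\gamma)T^a$ among loops of period $T\leq P_a$. It exists by Tonelli's compactness theorem. It is a closed solution, and its action $A$ satisfies $AT^a\leq C_1A_0$. We may assume $A>0$.

By (\ref{standing}) and the same compactness, the $L_0$-action of loops of period at most $T_*$ has a positive lower bound. As $A$ and $\|V\|_{C^0}$ tend to zero with $A_0$, we get $T\geq T_*$, and then $T^2A\leq\kappa$.

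It remains to estimate the gap. Let $g=\dist(\gamma_0(s),\gamma_0(t))$ with $\dist(s-t,T\Z)\geq\frac14$, and suppose $g^2<\Lambda A$. Then $g$ is small, so (\ref{bilip}) forces $\dist(s-t,T\Z)\geq\frac12$. An exchange splits $\gamma_0$ into two loops with total action at most $A+Cg^2$. Both actions are nonnegative. One of the loops has period at most $T/2$, so its action is at least $2^aA$. Hence $Cg^2\geq(2^a-1)A$, which contradicts the choice of $a$.
\end{proof}

\section{Channel potentials and Location of Aubry sets}\label{S3}

\subsection{The channel}

Let $\epsilon$ be small. Let $K$ be a constant depending only on $L_0$, large compared with all the constants $C$ below and with $T_0$ and $1/\delta_0$. For $B>0$ put
\[
g=K\sqrt B/\epsilon .
\]
We consider triples $(L,\gamma,B)$ with the following property.

\medskip
{\bf (S)} $L$ is admissible and $m(L)\geq0$. The loop $\gamma$ has period $T$, has the least action among loops of that period, and
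\[
A_L(\gamma)\leq B,\qquad T\geq K/\epsilon,\qquad Tg\leq1,\qquad\gap(\gamma)\geq10g .
\]

Then $g$ is small. By (\ref{bilip}) and the gap condition, $\gamma$ is a smooth embedded curve in $N$ with bounded curvature and a tubular neighborhood of radius $2g$. Fix a smooth nondecreasing function $\chi:[0,\infty)\to[0,1]$ with $\chi(s)=s$ on $[0,\frac14]$ and $\chi=1$ on $[1,\infty)$. The {\bf channel} of $\gamma$ is
\[
W=g^2\chi(d^2/g^2),\qquad d=\dist(\cdot,\gamma).
\]
It is smooth, $\|W\|_{C^2}\leq C$, and $\min(d^2,g^2/4)\leq W\leq g^2$. Put $\widehat L=L+\epsilon W$. We assume that $\widehat L$ is admissible, as it will be in the application. The curve $\gamma$ is still a solution of $\widehat L$.

For a solution $\xi$ of $\widehat L$, let $d(t)$ be the distance from $\xi(t)$ to $\gamma$. Let $D(t)$ be the distance in phase space to the orbit of $\gamma$. Gronwall's inequality gives
\begin{equation}\label{gronwall}
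d(t)\leq D(t)\leq CD(t')\quad\text{for }|t-t'|\leq2 .
\end{equation}

\begin{Lem}\label{follow}
Assume {\bf (S)}. Let $\xi:\R\to M$ be a solution of $\widehat L$ such that
\begin{equation}\label{Dd}
D(t)\leq C\big(d(t)+\sqrt B\,\big)\quad\text{for all }t .
\end{equation}
\begin{enumerate}
\item Let $J$ be an interval of length $\frac12$ with $\int_JW(\xi)\,dt\leq CB/\epsilon^2$. Then $d(t)\leq C\sqrt B/\epsilon$ whenever $\dist(t,J)\leq1$.
\item Suppose $d(t)\leq C\sqrt B/\epsilon$ for all $t$. Then there is a $C^1$ function $\sigma:\R\to\R$ with $|\dot\sigma-1|\leq\frac1{4T}$ such that
\[
d(t)\leq\dist\big(\xi(t),\gamma(\sigma(t))\big)\leq Cd(t)\leq g/2 .
\]
In the periodic case $\sigma(t)-t$ is a constant integer.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Some $t'\in J$ has $W(\xi(t'))\leq CB/\epsilon^2<g^2/4$. Thus $d(t')\leq C\sqrt B/\epsilon$, and we apply (\ref{Dd}) and (\ref{gronwall}).

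(2) We have $D\leq Cg/K$. By the gap condition, the point of the orbit of $\gamma$ nearest in phase space lies on the same strand as the point nearest in $N$. In the autonomous case let $\sigma(t)$ be a continuous lift of the parameter of the nearest point in $N$. In tubular coordinates,
\[
|\dot\sigma-1|\leq CD\leq Cg/K\leq 1/(4T).
\]
In the periodic case take instead the point of that strand which has the same phase as $\xi(t)$.
\end{proof}

\subsection{Adjusting the period}

We need one more property of the loop.

\medskip
{\bf (M)} Every loop with period in $[T-\frac12,T+\frac12]$ has mean action at least $A_L(\gamma)/T$.
\medskip

In the periodic case {\bf (M)} is already contained in {\bf (S)}. In the autonomous case we obtain it with a first channel.

\begin{Lem}\label{adjust}
In the autonomous case, let $(L,\gamma,B)$ satisfy {\bf (S)}. Suppose also that
\[
A_L(\gamma)\leq B/2,\quad T-1\geq K/\epsilon,\quad (T+1)g\leq1,\quad\gap(\gamma)\geq11g .
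\]
Then there is a loop $\xi$ such that $(\widehat L,\xi,B)$ satisfies {\bf (S)} and {\bf (M)}.
\end{Lem}
\begin{proof}
Let $\xi$ minimize the mean $\widehat L$-action among loops with period in $[T-1,T+1]$, and let $T'$ be its period. Comparison with $\gamma$ gives $A_{\widehat L}(\xi)\leq B$. Since $A_L(\xi)\geq0$, we get $\int_\xi W\,dt\leq B/\epsilon$.

If $d(t)$ is small, an exchange merges $\xi$ and $\gamma$ into one loop. Its $\widehat L$-action is nonnegative and at most $2B+Cd(t)^2-cD(t)^2$. This proves (\ref{Dd}) when $d(t)$ is small. Otherwise (\ref{Dd}) holds because $D$ is bounded.

Both parts of Lemma \ref{follow} now apply. The difference $\sigma(T')-\sigma(0)$ is a multiple of $T$ and lies within $\frac12$ of $T'$. So it equals $T$, and $|T'-T|\leq\frac12$. This gives {\bf (M)}.

Two times whose distance modulo $T'$ is at least $\frac12$ are sent by $\sigma$ to times whose distance modulo $T$ is at least $\frac14$. The corresponding points of $\xi$ are therefore at least $11g-g$ apart. Times at distance between $\frac14$ and $\frac12$ are covered by (\ref{bilip}). Hence $\gap(\xi)\geq10g$.
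\end{proof}

\subsection{Location of the minimizing orbits}

\begin{Pro}\label{lock}
If {\bf (S)} and {\bf (M)} hold, then $\gamma$ is a minimizing loop of $\widehat L$.
\end{Pro}
\begin{proof}
Put $A=A_L(\gamma)$ and $m=m(\widehat L)$. Then $0\leq m\leq A/T$, and we must prove $m\geq A/T$. Let $\mu$ be an ergodic minimizing measure of $\widehat L$, and let $\xi$ be a $\mu$-typical orbit. It is semi-static.

\smallskip
{\it Step 1: $\xi$ satisfies (\ref{Dd}).} If $d(t)$ is small, use an exchange to insert the loop $\gamma$ into $\xi$ at time $t$. The $(\widehat L-m)$-action cannot decrease, so
\[
0\leq A-mT+Cd(t)^2-cD(t)^2 .
\]
This gives (\ref{Dd}), as in the preceding proof.

\smallskip
{\it Step 2: $\xi$ never leaves the channel.} Put $r=\sqrt{2B/\epsilon}\leq g/2$. By {\bf F2},
\[
\epsilon\int W d\mu\leq m<\epsilon r^2 .
\]
So $d(t)\leq r$ at arbitrarily large positive and negative times. Let $(s_1,s_2)$ be a component of $\{t:d(t)>r\}$. If its length is at most $1$, then $d\leq Cr$ on it, by (\ref{gronwall}) and (\ref{Dd}).

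Suppose it is longer. Run three times around $\gamma$, and choose parameters $\sigma_1,\sigma_2$ with $\sigma_2-\sigma_1\in[T,2T)$ such that $\gamma(\sigma_i)$ is within $Cr$ of $\xi(s_i)$. Make exchanges at $(s_1,\sigma_1)$ and $(s_2,\sigma_2)$. They produce two curves:
\begin{itemize}
\item an arc with the endpoints of $\xi|_{[s_1-1,s_2+1]}$, running along $\gamma|_{[\sigma_1,\sigma_2]}$;
\item a loop $\zeta$ made of $\xi|_I$, where $I=[s_1+\frac18,s_2-\frac18]$, and of a remaining part of duration at most $3T$.
\end{itemize}
Since $\xi$ is semi-static, $A_{\widehat L-m}(\zeta)\leq3B+Cr^2$. Since $A_L(\zeta)\geq0$, it follows that
\[
\int_\zeta(\epsilon W-m)\,dt\leq3B+Cr^2 .
\]
On $I$ we have $\epsilon W\geq\epsilon r^2\geq2m$. The remaining part contributes at least $-3Tm\geq-3B$. Therefore $\int_IW(\xi)\,dt\leq CB/\epsilon^2$. By Lemma \ref{follow}(1), $d\leq C\sqrt B/\epsilon$ on $(s_1,s_2)$. This bound thus holds on all of $\R$.

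\smallskip
{\it Step 3: closing one lap.} Take $\sigma$ from Lemma \ref{follow}(2), and define the bounded function $y$ by
\[
y(\sigma(t))=\dist\big(\xi(t),\gamma(\sigma(t))\big).
\]
Then $W(\xi(t))\geq c\,y(\sigma(t))^2$. Given $x\in\R$, let $s,s'$ be the times with $\sigma(s)=x$ and $\sigma(s')=x+T$. Then $|s'-s-T|\leq\frac12$, and
\[
\dist(\xi(s),\xi(s'))\leq y(x)+y(x+T).
\]
Corollary \ref{return} closes this lap into a loop $\zeta$ with
\[
A_{\widehat L-m}(\zeta)\leq C\big(y(x)^2+y(x+T)^2\big).
\]
On the other hand, {\bf (M)} gives $A_{L-m}(\zeta)\geq(T-\frac12)(A/T-m)$. Adding the contribution of the channel, we obtain
\[
(T-\tfrac12)\Big(\frac AT-m\Big)+c\,\epsilon\int_{x+1}^{x+T-1}y^2\leq C\big(y(x)^2+y(x+T)^2\big).
\]
Integrating over $x\in[0,R]$ gives, as $R\to\infty$,
\[
R\,(T-\tfrac12)\Big(\frac AT-m\Big)+\big(c\,\epsilon(T-2)-2C\big)\int_0^Ry^2\leq O(1).
\]
The second term is nonnegative because $\epsilon T\geq K$. Hence $m\geq A/T$.
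\end{proof}

\subsection{Hyperbolicity}

\begin{Lem}\label{hyp}
Let $L$ be a smooth Lagrangian with a minimizing loop $\gamma$. There are arbitrarily $C^\infty$-small potentials $W$ such that the Ma\~n\'e set of $L+W$ is the orbit of $\gamma$, and this orbit is hyperbolic.
\end{Lem}
\begin{proof}
By {\bf F3}, the image of $\gamma$ in $N$ is an embedded circle or a point. Let $W$ be a small multiple of a smooth function which equals $\dist(\cdot,\gamma)^2$ near this image and is positive away from it. Then $m(L+W)=m(L)$, and the projected Aubry set of $L+W$ lies in $\{W=0\}$. By {\bf F3}, the Aubry and Ma\~n\'e sets are both the orbit of $\gamma$.

Let $\mathcal J$ be the Jacobi operator of $L+W$ along $\gamma$. The second variation of $L$ along $\gamma$ is nonnegative. So for compactly supported complex vector fields $Y$,
\begin{equation}\label{index}
\int\langle Y,\mathcal JY\rangle\,dt\geq c_1\int|Y^\perp|^2dt,\qquad c_1>0,
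\end{equation}
where $Y^\perp$ is the component normal to the image of $\gamma$ in $N$.

Suppose the orbit is not hyperbolic. Then there is a Jacobi field $J$ such that $|J^\perp|$ is periodic and not identically zero, and one of the following holds:
\begin{itemize}
\item $J$ and $\dot J$ are bounded;
\item $L$ is autonomous, $J=J_0+kt\dot\gamma$ with $J_0$ periodic, and $J$ is tangent to the energy level.
\end{itemize}
We construct $Y$ equal to $J$ on $[-R,R]$ such that the left side of (\ref{index}) stays bounded as $R\to\infty$. This contradicts (\ref{index}).

In the first case, cut off $J$ on two unit intervals. In the second case, interpolate on $[R,R+1]$ between $J$ and the Jacobi field $kR\dot\gamma$. There $\mathcal JY$ and $Y-kR\dot\gamma$ are bounded. Also $\int_R^{R+1}\langle\dot\gamma,\mathcal JY\rangle\,dt=0$, because the Wronskian of $\dot\gamma$ and $J$ is the variation of the energy. So this interval contributes $O(1)$. Continue with $Y=f(t)\dot\gamma$, where $f$ goes from $kR$ to $0$ in time $R^2$. This contributes $\int|\dot f|^2\,\partial_{vv}L(\dot\gamma,\dot\gamma)\,dt=O(1)$. Do the same at $-R$.
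\end{proof}

\section{Local connecting orbits and transition chains}\label{S4}

In this section we are in the periodic case. We use Theorem \ref{main1}, whose proof in Section \ref{S5} depends only on the preceding sections. For $V\in O_c$, let $\Gamma_c$ be the hyperbolic orbit $\tN(c)$ of $L+V$. For a segment of classes put
\[
\mathcal K(c,c',V)=\bigcup_{b\in[c,c']}\tG(b).
\]
By {\bf F4} this set is compact and upper semicontinuous in $V$.

\begin{defn}
A {\bf transition chain} from $\Gamma$ to $\Gamma'$ is a finite sequence of hyperbolic periodic orbits, starting with $\Gamma$ and ending with $\Gamma'$, together with a transversal heteroclinic orbit from each to the next. If $\Gamma=\Gamma'$ the sequence may have only one term.
\end{defn}

\begin{Pro}\label{chain}
Let $c,c'$ be rational classes, let $V_0\in C^2(N)$, and let $\mathcal O$ be an open set containing $\mathcal K(c,c',V_0)$. Arbitrarily close to $V_0$ there is $V\in O_c\cap O_{c'}$ with a transition chain from $\Gamma_c$ to $\Gamma_{c'}$ contained in $\mathcal O$.
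\end{Pro}

We may assume $c'=c+\ell_0e$, where $e\neq0$ is an integral class and $\ell_0>0$. Choose a smooth map $\theta:M\to\T$ with $[d\theta]=e$. Put
\[
\pi:N\to\T^2,\qquad \pi(q,t)=(\theta(q),t).
\]
A function on $\T^2$ is regarded as a potential by composing it with $\pi$.

In the next two subsections we fix classes $b$ and $b'=b+\ell e$ in $[c,c']$, with $\ell>0$. We also fix a smooth $V\in O_b\cap O_{b'}$ with $\|V-V_0\|_{C^2}\leq1$ and $\mathcal K(c,c',V)\subset\mathcal O$. Constants $C$ now depend only on $L,V_0,c,c',\theta$.

\subsection{Modified Lagrangian}

Let $\beta\geq0$ be a smooth function on $\T$ with integral $1$, and let $F$ be a smooth function on $\T^2$. Suppose both vanish for $t$ near $0$. For a large integer $T$ put $\delta=\ell/T$. We add to $L+V$ the force
\begin{equation}\label{force}
\delta\big(\beta(t)+\partial_\theta F(\theta,t)\big)\,d\theta\quad\text{for }0\leq t\leq T,
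\end{equation}
and no force at other times.

\begin{Lem}\label{drift}
Fix neighborhoods of $\Gamma_b$ and $\Gamma_{b'}$. For large $T$, the forced system has a solution $\xi$ with speed at most $C$ whose orbit lies in $\mathcal O$. For $t\leq0$ it stays in the first neighborhood, and it tends to $\Gamma_b$ as $t\to-\infty$. For $t\geq T$ it stays in the second, and it tends to $\Gamma_{b'}$ as $t\to+\infty$.
\end{Lem}
\begin{proof}
The forced system has the Lagrangian
\[
L^T=L+V-\omega_b-\rho(t)\,d\theta+\delta\,\mathbf 1_{[0,T]}(t)F,\qquad \rho(t)=\delta\int_0^t\beta\,\mathbf 1_{[0,T]} .
\]
It equals the Lagrangian of class $b$ for $t\leq0$, and that of class $b'$ for $t\geq T$. For large $T$ the force (\ref{force}) has norm at most $1$. By (\ref{complete}), the usual proof of {\bf F1} applies to $L^T$, with a uniform speed bound.

Take the weak KAM solutions $u^-$ of class $b$ and $u^+$ of class $b'$. Let $\xi:[0,T]\to M$ minimize
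\[
u^-(\xi(0),0)+\int_0^TL^T(\xi,\dot\xi,t)\,dt-u^+(\xi(T),0).
\]
Extend it to the past and the future by calibrated half-orbits. By {\bf F5} the extended curve is minimal for $L^T$, so it is a solution.

Let $T\to\infty$. Any limit of integer translates of $\xi$ is minimal for some class in $[b,b']$. So the orbit lies in $\mathcal O$ for large $T$.

Now consider translates centered at times $t_T\leq0$. For $0\leq t\leq T$, the curve $\xi$ minimizes $u^-(\xi(0),0)+\int_0^tL^T$ among curves with its endpoint at time $t$. Hence any limit of these translates is calibrated by $u^-$ on all of $\R$, and so it lies on $\tN(b)=\Gamma_b$. The whole past of $\xi$ is therefore uniformly close to $\Gamma_b$. By hyperbolicity it lies on the local unstable manifold. The future is treated in the same way.
\end{proof}

\subsection{Replacing the force by a potential}

The following lemma is proved in the Appendix.

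\begin{Lem}\label{step}
Let $\Lambda\geq1$, $n\geq1$, and let $\theta_1,\dots,\theta_n:\R\to\R$ be $\Lambda$-Lipschitz functions. There is a smooth function $\psi:\R^2\to[0,1]$ such that
\begin{itemize}
\item $\psi(\theta,t)=0$ for $\theta\leq\frac18$, and $\psi(\theta,t)=1$ for $\theta\geq\frac78$;
\item $\partial_\theta\psi=0$ on all the graphs $\theta=\theta_i(t)$;
\item $|D\psi|\leq C_\Lambda$ and $|D^2\psi|\leq C_\Lambda n$.
\end{itemize}
\end{Lem}

\begin{Lem}[Connecting Lemma]\label{connect}
Let $\Omega\subset\T^2$ be open, of area greater than $\frac34$, and disjoint from the projections of $\Gamma_b$ and $\Gamma_{b'}$. There are a compact set $Z\subset\Omega$ and smooth functions $W_T$ on $\T^2$, defined for large $T$, such that:
\begin{enumerate}
\item $\|W_T\|_{C^1}\to0$ as $T\to\infty$;
\item off $Z$, we have $\partial_\theta W_T=0$ and $D^2W_T\to0$ uniformly;
\item $|D^2W_T|\leq C_0\ell$, where $C_0$ depends only on $L,V_0,c,c',\theta$;
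\item $L+V+W_T$ has an orbit in $\mathcal O$ asymptotic to $\Gamma_b$ in the past and to $\Gamma_{b'}$ in the future.
\end{enumerate}
\end{Lem}
\begin{proof}
Divide $\T^2$ into closed squares of side $1/p$. Call a square {\bf free} if it lies in $\Omega$, and let $Z$ be the union of the free squares. Fix a large $p$ such that $Z$ has area at least $\frac34$. A {\bf row} consists of the $p$ squares over one time interval. It is {\bf good} if at least half of its squares are free. At least half of the rows are good.

Choose $0\leq\beta\leq4$ with integral $1$, supported in the interiors of the time intervals of the good rows. On each good row choose a smooth function $\varphi(\theta)$ with $\varphi(\theta+1)=\varphi(\theta)+1$, whose derivative is supported in one free square. Put $F=\beta(\varphi-\theta)$. The force (\ref{force}) is then $\delta\beta\,\partial_\theta\varphi\,d\theta$. Lemma \ref{drift} gives a solution $\xi$ whose projection avoids $Z$ for $t\notin[0,T]$.

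The projection of $\xi|_{[0,T]}$ consists of $T$ graphs over $0\leq t\leq1$, each $C$-Lipschitz. Each graph meets at most $C$ squares of a given row. So, with a larger $C$, every good row has at least $p/4$ free squares which are each met by at most $CT/p$ graphs.

In each of these squares $Q$ apply Lemma \ref{step}, rescaled by the factor $1/p$. We get a step $\psi_Q$ from $0$ to $1$ across $Q$ with
\[
\partial_\theta\psi_Q=0\ \text{on the graphs},\qquad |D\psi_Q|\leq Cp,\qquad|D^2\psi_Q|\leq Cp^2\cdot T/p .
\]
Extend it to the row so that it is locally constant off the copies of $Q$ and $\psi_Q(\theta+1,t)=\psi_Q(\theta,t)+1$. Let $\Phi$ be the average of the steps $\psi_Q$ in the row. Their derivatives have disjoint supports, so
\[
|D\Phi|\leq C,\qquad |D^2\Phi|\leq CT .
\]

Now define
\[
W_T=\delta\,\beta(t)\,(\varphi-\Phi).
\]
This function is periodic in $\theta$, and it is smooth because $\beta$ vanishes near the boundaries of the rows. The data $p,\beta,\varphi$ do not depend on $T$. So $W_T$ and its first two derivatives are $O(1/T)$, except for the term $\delta\beta D^2\Phi$. This term is supported in $Z$ and bounded by $C\delta T=C\ell$. We obtain (1)--(3).

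Along $\xi|_{[0,T]}$ we have $\partial_\theta\Phi=0$, so the force of $W_T$ equals (\ref{force}). At all other times the force of $W_T$ vanishes along $\xi$. Thus $\xi$ is a solution of $L+V+W_T$, which proves (4).
\end{proof}

\subsection{Construction of the transition chain}

If we simply added the bounds (3) along $[c,c']$, we would get $C_0\ell_0$, which is not small. We use the freedom in the choice of $\Omega$ to prevent this.

\begin{proof}[Proof of Proposition \ref{chain}]
Let $\epsilon$ be small. Take $\ell=\ell_0/k$, with $k$ so large that
\[
C_0\ell<\epsilon,\qquad 2C_0^2\ell_0\ell<\epsilon^2/4 .
\]
Put $b_j=c+j\ell e$ for $0\leq j\leq k$. By Theorem \ref{main1} there is a smooth $V_1\in\bigcap_jO_{b_j}$, as close to $V_0$ as we like, with $\mathcal K(c,c',V_1)\subset\mathcal O$. Write $\Gamma_j=\Gamma_{b_j}$.

We construct smooth functions $S_0=0,S_1,\dots,S_k$ on $\T^2$ with the following properties.
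\begin{enumerate}
\item[(a)] $\|S_j\|_{C^1}<\epsilon$, $\ \sup|D^2S_j|<2\epsilon$, and $\int_{\T^2}|D^2S_j|^2\leq2jC_0^2\ell^2$.
\item[(b)] For $L+V_1+S_j$, each $\Gamma_i$ is still hyperbolic and equal to $\tN(b_i)$. Also $\mathcal K(c,c',V_1+S_j)\subset\mathcal O$.
\item[(c)] For $1\leq i\leq j$, this system has an orbit $\xi_i$ in $\mathcal O$ from $\Gamma_{i-1}$ to $\Gamma_i$.
\end{enumerate}

Suppose $S_{j-1}$ is given. Let $P\subset\T^2$ be the projection of all the $\Gamma_i$ and of $\xi_1,\dots,\xi_{j-1}$. It is compact and has area zero. By (a) and Chebyshev's inequality, the open set
\[
\Omega=\{|D^2S_{j-1}|<\epsilon\}\setminus P
\]
has area greater than $\frac34$. Apply Lemma \ref{connect} to $V_1+S_{j-1}$ and the classes $b_{j-1},b_j$. Put $S_j=S_{j-1}+W_T$, with $T$ large.

On $Z$ we have $|D^2S_j|<\epsilon+C_0\ell<2\epsilon$. Off $Z$ the Hessian changes arbitrarily little, and so does the $C^1$ norm. Integration by parts shows that $\int\langle D^2S_{j-1},D^2W_T\rangle\to0$. So $\int|D^2S_j|^2$ exceeds $\int|D^2S_{j-1}|^2$ by at most $2C_0^2\ell^2$. This proves (a).

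The equations of motion are unchanged over a neighborhood of $P$ which does not depend on $T$. So the earlier orbits persist, and (c) holds. By {\bf F4}, the new set $\tN(b_i)$ lies in an isolating neighborhood of $\Gamma_i$, and hence equals $\Gamma_i$. The same fact gives the rest of (b). This completes the induction.

Discard the indices $i$ with $\Gamma_{i-1}=\Gamma_i$. It remains to make the other $\xi_i$ transversal. Two distinct solutions occupy the same position only at isolated times. So for all but countably many $t_0$, a small neighborhood of $(\xi_i(t_0),t_0)$ in $N$ meets no other strand of the chain. By the convexity of $L$, we can also choose $t_0$ so that the unstable space $E^u$ of $\xi_i$ at time $t_0$ is transversal to the vertical.

Add a potential supported in this neighborhood and equal to $\frac12\lambda\beta_0(t)|q-\xi_i(t)|^2$ near the strand, where $\beta_0\geq0$ has integral $1$. All orbits of the chain persist. As $\beta_0$ concentrates at $t_0$, the effect on $E^u$ tends to the shear
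\[
(\delta q,\delta p)\mapsto(\delta q,\delta p+\lambda\,\delta q).
\]
The sheared space is transversal to the Lagrangian space $E^s$ for all but finitely many $\lambda$. So, for a sufficiently concentrated $\beta_0$, the determinant expressing transversality is nonzero for some $\lambda$. It is analytic in $\lambda$, hence nonzero for arbitrarily small $\lambda$. Since $O_c\cap O_{c'}$ is open, the proposition follows.
\end{proof}

\section{Proof of the Main Conclusions}\label{S5}

\begin{proof}[Proof of Theorem \ref{main1}]
A hyperbolic orbit has a neighborhood in which its continuation is the only invariant set, for all $C^1$-close flows. For an autonomous periodic orbit this holds on each nearby energy level. By {\bf F3} and {\bf F4}, the set $\{(c,V):V\in O_c\}$ is therefore open.

For density we absorb $\omega_c$ into $L$. Any $C^2$ potential can be approximated by a smooth one for which the minimizing measure is unique. Let $L_0$ be the resulting Lagrangian, normalized so that $m(L_0)=0$. By Lemma \ref{hyp}, it is enough to find a smooth potential of $C^2$ norm at most $C\epsilon$ which creates a minimizing loop. So we may assume (\ref{standing}).

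Apply Proposition \ref{separated} with
\[
\Lambda=242K^2/\epsilon^2,\qquad T_*=K/\epsilon+1,
\]
and with $\kappa$ very small. If it gives a minimizing loop, we are done. Otherwise it gives $L$ and $\gamma_0$. Put $B=2A$. Then $\gap(\gamma_0)\geq11g$, and $(T+1)g\leq1$ for small $\kappa$. Thus {\bf (S)} holds, together with the additional hypotheses of Lemma \ref{adjust}.

In the periodic case we apply Proposition \ref{lock} directly. In the autonomous case we first apply Lemma \ref{adjust}. Each channel has $C^2$ norm at most $C\epsilon$, and its $C^0$ norm tends to zero with $\kappa$. So all the Lagrangians involved are admissible, and the last one has a minimizing loop. This proves that $O_c$ is dense.

Finally, the intersection of the $O_c$ over all rational classes $c$ is residual. For $V$ in this intersection, the open set $\{c:V\in O_c\}$ contains all rational classes.
\end{proof}

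\begin{proof}[Proof of Theorem \ref{main2}]
Let $c,c'$ run over the rational classes, and let $\mathcal O$ run over the finite unions of elements of a countable basis of the phase space. The set $\{V:\mathcal K(c,c',V)\subset\mathcal O\}$ is open. Inside it, consider the potentials in $O_c\cap O_{c'}$ having a transition chain in $\mathcal O$ from $\Gamma_c$ to $\Gamma_{c'}$. They form an open set by transversality, and a dense one by Proposition \ref{chain}.

Removing countably many nowhere dense sets, we get a residual set of potentials $V$ with the following property. For all rational $c,c'$, every neighborhood of $\mathcal K(c,c',V)$ contains a transition chain from $\Gamma_c$ to $\Gamma_{c'}$.

Fix such a $V$. Let $(b_i)_{i\in\Z}$ be rational classes. Take a chain from $\Gamma_{b_i}$ to $\Gamma_{b_{i+1}}$ in the $\frac1{|i|+1}$-neighborhood of $\mathcal K(b_i,b_{i+1},V)$. By the $\lambda$-lemma \cite{PM} and compactness, some trajectory follows these chains in order. It stays in the $i$-th neighborhood while it follows the $i$-th chain, and it passes as close to each $\Gamma_{b_i}$ as we prescribe.

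For (1), choose $b_i$ so close to $c_i$ that $\Gamma_{b_i}$ lies in the interior of $U_i$. This is possible by {\bf F4}.

For (2), choose $b_i\to c^\pm$ as $i\to\pm\infty$, and use the upper semicontinuity of $\tG$.

For (3), let $b_i\to c^-$ as $i\to-\infty$, and let $b_i$ go to infinity along a rational ray as $i\to+\infty$. It suffices to check that $\tG(b)$ leaves every compact set as $|b|\to\infty$. An orbit starting in a fixed compact set has bounded speed for one unit of time. There is a curve with the same endpoints and bounded speed which makes one extra turn around a cycle $h$ from a fixed finite generating set, with $\langle b,h\rangle\geq|b|/C$. For large $|b|$ this curve has smaller $(L+V-\omega_b)$-action. So the orbit does not belong to $\tG(b)$.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{exchange}}

Take $s=0$ for notation, and work in a chart on a short interval $[-\tau,\tau]$, with $g_0\leq\tau\leq\frac18$. Put $x=(\xi_1+\xi_2)/2$ and $y=(\xi_2-\xi_1)/2$. The Euler--Lagrange vector field is uniformly Lipschitz for bounded speeds, so
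\[
y(t)=y(0)+t\dot y(0)+O(t^2\Delta),\qquad \dot y(t)=\dot y(0)+O(t\Delta).
\]
Let $w$ be the affine function with $w(-\tau)=-y(-\tau)$ and $w(\tau)=y(\tau)$. Then
\[
|w|\leq C(g+\tau\Delta),\qquad|\dot w|\leq C(g/\tau+\tau\Delta).
\]
Set $\zeta_1=x+w$ and $\zeta_2=x-w$ on $[-\tau,\tau]$, and use the original curves outside this interval.

For a curve $z$ with $z$ small and $\dot z$ bounded, put
\[
E(z)=L(x+z,\dot x+\dot z,t)+L(x-z,\dot x-\dot z,t)-2L(x,\dot x,t).
\]
Taylor's formula and the convexity in the velocity give
\[
c|\dot z|^2-C|z|^2\leq E(z)\leq C(|z|^2+|\dot z|^2).
\]
The change of the total action is therefore
\[
\int_{-\tau}^\tau\big(E(w)-E(y)\big)\,dt\leq Cg^2/\tau+C\tau^3\Delta^2-c\,\tau\Delta^2 .
\]
Fixing a small $\tau$ proves the lemma.\qed

\subsection{Proof of Lemma \ref{step}}

Put $\rho=1/(100n)$, and let $G$ be the union of the strips $\{|\theta-\theta_i(t)|<\rho\}$. By a {\bf path} we mean a graph $\{(s,\tau(s)):s\leq s_0\}$, where $\tau$ is $\frac1{2\Lambda}$-Lipschitz. Its {\bf weight} is the measure of $\{s\leq s_0:(s,\tau(s))\in G\}$. The function $s-\theta_i(\tau(s))$ has derivative at least $\frac12$ almost everywhere. So every weight is at most $4n\rho=\frac1{25}$.

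Define
\[
w(\theta,t)=\sup\{\text{weight}-h\},
\]
where the supremum is over $h\geq0$ and over paths ending at $(\theta+h,t)$. Then $0\leq w\leq\frac1{25}$. Using the same path, or extending it with constant $t$, we see that for $k>0$
\[
0\leq w(\theta+k,t)-w(\theta,t)\leq k .
\]
Equality holds on the right if the segment $[\theta,\theta+k]\times\{t\}$ lies in $G$. Extending a path by a segment of slope $\pm\frac1{2\Lambda}$ shows that $w$ is $2\Lambda$-Lipschitz in $t$.

Let $\bar w$ be the mollification of $w$ at radius $\rho/(2+2\Lambda)$, and put $f=\theta-\bar w$. Then $\partial_\theta f=0$ on the given graphs, and
\[
|f-\theta|\leq\tfrac1{25},\qquad |Df|\leq C_\Lambda,\qquad |D^2f|\leq C_\Lambda n .
\]
Take $\psi=\chi_0\circ f$, where $\chi_0:\R\to[0,1]$ is a fixed smooth function equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac34,\infty)$.\qed

\end{document}
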